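\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\G}{\mathbb{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\ot}{\otimes}
\newcommand{\vt}{\mathbin{\bar{\otimes}}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Amenability and operator amenability\\ of quantum group algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the convolution algebra $L^1(\G)$ of a locally compact quantum group $\G$ is amenable if and only if $\G$ is amenable and co-amenable and $L^\infty(\G)$ is subhomogeneous. We also prove that $L^1(\G)$ is operator amenable if and only if $\G$ is co-amenable and its Drinfeld double is amenable. This leads to an amenable, co-amenable Kac algebra whose convolution algebra is not operator amenable, so that the conjectured common extension of the theorems of Johnson and Ruan fails even for Kac algebras. It also leads to a quantum group with non-trivial scaling group whose convolution algebra is operator amenable.
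\end{abstract}

\section*{Introduction}

By a theorem of B.\ E.\ Johnson (\cite{Joh1}), a locally compact group $G$ is amenable precisely when $L^1(G)$ is an amenable Banach algebra. This theorem has two counterparts for the Fourier algebra $A(G)$. Z.-J.\ Ruan showed in \cite{Rua1} that amenability of $G$ is equivalent to operator amenability of $A(G)$. B.\ E.\ Forrest and V.\ Runde showed in \cite{FR} that $A(G)$ is amenable in Johnson's sense exactly when $G$ is virtually abelian.

Both $L^1(G)$ and $A(G)$ are instances of the convolution algebra $L^1(\G)$ of a locally compact quantum group (\cite{KV1}). One would therefore like to know for which $\G$ this algebra is operator amenable, and for which $\G$ it is amenable.

The first problem goes back to Ruan's paper \cite{Rua2}, which solves it for discrete Kac algebras. If $L^1(\G)$ is operator amenable, then $\G$ is amenable and co-amenable. The converse has been conjectured for Kac algebras, and more tentatively for all $\G$ (see \cite{Dual} and \cite[Conjecture 1]{CLR}). M.\ Caspers, H.\ H.\ Lee, and \'E.\ Ricard refuted the wider conjecture: for compact $\G$, the algebra $L^1(\G)$ is operator amenable if and only if $\G$ is co-amenable and of Kac type (\cite{CLR}). J.\ Crann found the same obstruction for discrete $\G$ (\cite{Cra}). These results support the conjecture for Kac algebras, and they suggest that the Kac condition is always necessary.

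Less is known about the second problem. M.\ Kalantar and M.\ Neufang observed that, if $L^1(\G)$ is amenable, then the group-like unitaries in $L^\infty(\G)$ form a virtually abelian group (\cite{KN}). That group, however, may be trivial.

In this paper, we solve both problems for arbitrary $\G$. We show that $L^1(\G)$ is operator amenable if and only if $\G$ is co-amenable and has an amenable Drinfeld double (Theorem \ref{opthm}). We show that $L^1(\G)$ is amenable if and only if $\G$ is amenable and co-amenable and $L^\infty(\G)$ is subhomogeneous (Theorem \ref{amthm}). For the bicrossed product arising from a factorization $G=AB$ of a group, the first condition turns out to be the amenability of $G$, whereas amenability and co-amenability only involve $A$ and $B$. It follows that the conjecture for Kac algebras is false (Corollary \ref{kac}), and that the Kac condition is not necessary either (Corollary \ref{nonkac}).

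Our strategy comes from \cite{FR}. There, an approximate diagonal is read as a net of functions on $G\times G$ and is used to prove that the isometry $f\mapsto\check f$ of $A(G)$ is completely bounded; this excludes large matrix algebras from the group von Neumann algebra. We evaluate a diagonal on the multiplicative unitary instead, and, for amenable $L^1(\G)$, prove that the unitary antipode is completely bounded. The argument of \cite{FR} passes through the coset ring of $G \times G$, which is not available here. We replace it by a Radon--Nikod\'ym argument and an average over the dual quantum group. This requires a trivial scaling group, which we obtain with the help of the result on operator amenability. We therefore treat operator amenability first.

\section{Preliminaries}

Throughout, $\G$ is a locally compact quantum group with dual $\hat\G$. The facts in the next two paragraphs can be found in \cite{KV1} and \cite{KV2}.

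The von Neumann algebras $M:=L^\infty(\G)$ and $\hat M:=L^\infty(\hat\G)$ are in standard form on $H:=L^2(\G)$. We write $\iota$ for identity maps, $\omega_{\xi,\eta}:=\la\,\cdot\,\xi,\eta\ra$, and $\omega_\xi:=\omega_{\xi,\xi}$. The comultiplications and the left multiplicative unitary $W\in M\vt\hat M$ are related by
\begin{equation}\label{W}
 \Delta(x)=W^*(1\ot x)W,\qquad (\Delta\ot\iota)W=W_{13}W_{23},\qquad (\iota\ot\hat\Delta)W=W_{13}W_{12}.
\end{equation}
The left multiplicative unitary of $\hat\G$ is $W_{21}^*$. There are also unitaries $V\in\hat M'\vt M$ and $\hat V\in M'\vt\hat M$ with $\Delta(x)=V(x\ot1)V^*$ and $\hat\Delta(y)=\hat V(y\ot1)\hat V^*$, and the first leg of $\hat V$ generates $M'$. The predual $L^1(\G)$ of $M$ is a Banach algebra under $a*b:=(a\ot b)\Delta$. For $a\in L^1(\G)$, $x \in M$, and $\omega\in\hat M_*$, put
\[
 x\cdot a:=(a\ot\iota)\Delta(x),\qquad \lambda(a):=(a\ot\iota)W,\qquad w(\omega):=(\iota\ot\omega)W.
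\]
The map $\lambda$ is a homomorphism. The norm closures of the ranges of $\lambda$ and $w$ are weak$^*$ dense $C^*$-subalgebras of $\hat M$ and $M$, respectively.

The antipode is $S=R\tau_{-i/2}$, where $(\tau_t)_{t\in\R}$ is the scaling group and the unitary antipode $R$ is an involutive $^*$-anti-automorphism of $M$ commuting with $\tau$. The domain of $S$ is an algebra on which $S$ is anti-multiplicative, and
\begin{equation}\label{S}
 S(w(\omega))=(\iota\ot\omega)(W^*),\qquad \Delta\tau_t=(\tau_t\ot\tau_t)\Delta,\qquad (\tau_t\ot\hat\tau_t)W=W.
\end{equation}
We call $\G$ a {\it Kac algebra} if $\tau$ is trivial and the modular element is affiliated with the center of $M$.

We shall often slice with functionals that are not normal. For von Neumann algebras $N_1$, $N_2$ and $\phi\in N_1^*$, the map $\phi\ot\iota\colon N_1\vt N_2\to N_2$ is defined by $\omega((\phi\ot\iota)X)=\phi((\iota\ot\omega)X)$ for normal $\omega$. It is a pointwise weak$^*$ limit of slices by normal functionals. Hence it is an $N_2$-bimodule map, it commutes with normal completely bounded maps on the second leg, and it is unital and completely positive if $\phi$ is a state.

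The Banach space projective tensor product is denoted by $\ot^\gamma$, and the operator space projective tensor product by $\hat\ot$; recall that $L^1(\G)\hat\ot L^1(\G)=(M\vt M)_*$ (\cite{ER}). Both tensor squares of $L^1(\G)$ are bimodules through $a\cdot(b\ot c)=(a*b)\ot c$ and $(b\ot c)\cdot a=b\ot(c*a)$, and on both, convolution induces a contraction $\Delta_*$ into $L^1(\G)$. By \cite{Joh2} and \cite{Rua1}, the following agrees with the cohomological definitions:

\begin{definition}
An {\it approximate diagonal} is a bounded net $(d_\alpha)_\alpha$ such that
\[
 a\cdot d_\alpha-d_\alpha\cdot a\to0\quad\text{and}\quad a*\Delta_*d_\alpha\to a\qquad(a\in L^1(\G)).
\]
The algebra $L^1(\G)$ is {\it amenable} if there is such a net in $L^1(\G)\ot^\gamma L^1(\G)$, and {\it operator amenable} if there is one in $L^1(\G)\hat\ot L^1(\G)$. The infimum of the bounds of such nets is the {\it (operator) amenability constant}.
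\end{definition}

Amenability implies operator amenability, and in either case $(\Delta_*d_\alpha)_\alpha$ is a two-sided bounded approximate identity. In the operator case, a weak$^*$ cluster point $\psi\in(M\vt M)^*$ of $(d_\alpha)_\alpha$ satisfies
\begin{equation}\label{virt}
 (\iota\ot\psi)(\Delta\ot\iota)=(\psi\ot\iota)(\iota\ot\Delta)\qquad\text{and}\qquad(\psi\Delta\ot\iota)\Delta=\iota.
\end{equation}
Conversely, any $\psi$ as in (\ref{virt}), a so-called {\it virtual diagonal}, yields an approximate diagonal in $L^1(\G)\hat\ot L^1(\G)$ bounded by $\|\psi\|$ (\cite{Joh2}, \cite{Rua1}).

A {\it left invariant mean} is a state $m$ on $M$ with $(\iota\ot m)\Delta(x)=m(x)1$ for $x\in M$. If there is one, $\G$ is called {\it amenable}; composing with $R$ then gives a right invariant mean. The following is from \cite{BT}, with (ii) from \cite{HNR}:

\begin{theorem}\label{coam}
The following are equivalent, and they imply that $\hat\G$ is amenable:
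\begin{enumerate}
\item $L^1(\G)$ has a bounded approximate identity.
\item $L^1(\G)$ has a two-sided approximate identity consisting of states.
\item There is a net of unit vectors $\xi_\alpha\in H$ with $\|W(\xi_\alpha\ot\eta)-\xi_\alpha\ot\eta\|\to0$ for all $\eta\in H$.
\end{enumerate}
\end{theorem}

Under these conditions, $\G$ is called {\it co-amenable}.

We say that $M$ is {\it subhomogeneous} if, for some $N$, it is a direct sum of algebras of type $\mathrm{I}_k$ with $k\le N$; the least such $N$ is its {\it degree}. Part (i) of the next proposition is the observation on which \cite{FR} rests, transferred to our setting.

\begin{proposition}\label{flip}
\begin{enumerate}
\item If $R$ is completely bounded, then $M$ is subhomogeneous of degree at most $\|R\|_\cb$.
\item If $M$ is subhomogeneous of degree $N$, then the canonical map from $L^1(\G)\ot^\gamma L^1(\G)$ to $L^1(\G)\hat\ot L^1(\G)$ has an inverse of norm at most $N$.
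\end{enumerate}
\end{proposition}

\begin{proof}
Unless $M$ is subhomogeneous of degree less than $n$, it contains non-zero $n\times n$ matrix units $e_{jk}$. The matrix $[e_{kj}]_{j,k}$ has norm $1$. The elements $R(e_{kj})$, indexed by $(j,k)$, are again matrix units, so that $[R(e_{kj})]_{j,k}$ has norm $n$. This proves (i).

The adjoint of the map in (ii) is the inclusion of the completely bounded maps from $L^1(\G)$ to $M$ into the bounded ones. Every bounded map $T$ into $M$ satisfies $\|T\|_\cb\le N\|T\|$, because this holds for maps into $k\times k$ matrices with $k\le N$ (\cite[Section 2.2]{ER}).
\end{proof}

\section{Operator amenability of $L^1(\G)$}

Besides the action of $\G$ by translation, $M$ carries the adjoint action of $\hat\G$, given by
\[
 \gamma\colon M\to M\vt\hat M,\qquad x\mapsto W(x\ot1)W^*.
\]
For $\omega\in\hat M_*$ and a state $m$ on $M$, we put
\[
 \gamma_\omega:=(\iota\ot\omega)\gamma,\qquad \Psi_m:=(m\ot\iota)\gamma,\qquad T_m:=(\iota\ot m)\Delta.
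\]
Note that $a(T_mx)=m(x\cdot a)$ for $a\in L^1(\G)$.

\begin{definition}
A state $m$ on $M$ is {\it $\gamma$-invariant} if $\Psi_m(x)=m(x)1$ for all $x\in M$. A {\it doubly invariant mean} is a $\gamma$-invariant, left invariant mean.
\end{definition}

Crann studied $\gamma$-invariant states under the heading of inner amenability and used them to split $\Delta$ as a one-sided module map (\cite{Cra}). What matters below is that a single state has both invariance properties.

\begin{lemma}\label{basic}
Let $m$ be a state on $M$. Then:
\begin{enumerate}
\item If $\hat m$ is a left invariant mean on $\hat M$, then $\hat m\Psi_m$ is $\gamma$-invariant.
\item $T_m$ commutes with the maps $x\mapsto x\cdot a$. If $m$ is $\gamma$-invariant, then $T_m$ also commutes with the maps $\gamma_\omega$.
\item Let $m$ be left invariant. For $X\in M\vt\mathcal B(H)$ and $a\in L^1(\G)$, put $\Phi_m(X):=(m\ot\iota)(WXW^*)$ and $X\cdot a:=(a\ot\iota\ot\iota)(\Delta\ot\iota)X$. Then
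\[
 \Phi_m(X\cdot a)=(a\ot\iota)\bigl(W^*(1\ot\Phi_m(X))W\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The last identity in (\ref{W}) gives $\Psi_m(\gamma_\omega x)=(\omega\ot\iota)\hat\Delta(\Psi_mx)$, whence (i). The first part of (ii) is coassociativity. For the second, apply $\iota\ot m\ot\omega$ to
\[
 (\Delta\ot\iota)\gamma(x)=W_{13}\,(\iota\ot\gamma)(\Delta x)\,W_{13}^*.
\]
For (iii), apply $a\ot m\ot\iota$ to
\[
 W_{23}\,(\Delta\ot\iota)(X)\,W_{23}^*=W_{13}^*\,(\Delta\ot\iota)(WXW^*)\,W_{13}.\qedhere
\]
\end{proof}

We shall obtain doubly invariant means from invariant functionals on a finite-dimensional algebra. The next lemma is a version of the familiar quantum trace. Its point is that the functional depends only on the algebra, the basis, and the numbers $q_j$, and not on the action.

\begin{lemma}\label{trace}
Let $\B$ be an algebra with basis $x_1,\dots,x_N$, and let $\beta\colon\B\to M\ot\B$ be an injective homomorphism with $(\Delta\ot\iota)\beta=(\iota\ot\beta)\beta$. Write
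\[
 \beta(x_j)=\sum_ku_{jk}\ot x_k\qquad\text{and}\qquad x_jx=\sum_k\rho_{jk}(x)x_k\quad(x\in\B).
\]
Suppose that there are $q_1,\dots,q_N>0$ with $\tau_t(u_{jk})=(q_j/q_k)^{it}u_{jk}$. Then $f:=\sum_jq_j^{-1}\rho_{jj}$ satisfies $(\iota\ot f)\beta(x)=f(x)1$ for $x\in\B$.
\end{lemma}

\begin{proof}
We have $\Delta(u_{jl})=\sum_ku_{jk}\ot u_{kl}$, and thus $(1\ot u_{jl})W=\sum_kW(u_{jk}\ot u_{kl})$. The $u_{jk}$ lie in the domain of $S$, so we may slice the second leg with a normal functional and apply $S$. By (\ref{S}), this yields
\[
 (1\ot u_{jl})W^*=\sum_k(S(u_{jk})\ot1)W^*(1\ot u_{kl}).
\]
Multiplying by $W$ from the right, we get $1\ot u_{jl}=\sum_{k,r}S(u_{jk})u_{kr}\ot u_{rl}$. The rows of $u=[u_{jk}]$ are linearly independent, because $\beta$ is injective. This gives the first of the identities
\begin{equation}\label{inv}
 \sum_kS(u_{jk})u_{kl}=\delta_{jl}1,\qquad \sum_kq_k^{-1}S(u_{kl})u_{jk}=q_j^{-1}\delta_{jl}1.
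\end{equation}
The second follows by applying $S$, since $S^2(u_{jk})=(q_j/q_k)u_{jk}$.

Fix $x\in\B$, and let $X_{kl}:=(\iota\ot\rho_{kl})\beta(x)$. The relations $\beta(x_jx)=\beta(x_j)\beta(x)$ amount to the matrix identity $\rho(x)u=uX$. Hence, by (\ref{inv}),
\[
 \sum_kq_k^{-1}X_{kk}=\sum_{j,l}\rho_{lj}(x)\sum_kq_k^{-1}S(u_{kl})u_{jk}=f(x)1.\qedhere
\]
\end{proof}

The proof of the following criterion uses minimal idempotents as in M.\ Hamana's theory of equivariant injective envelopes (\cite{Ham}; see \cite{HHN} for Drinfeld doubles of compact quantum groups).

\begin{proposition}\label{crit}
Suppose that there are states $n$ and $\nu$ on $M$, with $n$ being $\gamma$-invariant, and $\delta\in(0,1)$ such that
\[
 \|T_ny\|\le1-\delta\qquad(y\in M,\ 0\le y\le1,\ \nu(y)\le\delta).
\]
Then $M$ has a doubly invariant mean.
\end{proposition}

\begin{proof}
The hypothesis implies that
\begin{equation}\label{lin}
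 \|T_ny\|\le1-\delta+\nu(y)\qquad(0\le y\le1).
\end{equation}
By (\ref{S}), we have $\gamma\tau_t=(\tau_t\ot\hat\tau_t)\gamma$ and $T_{n\tau_t}=\tau_{-t}T_n\tau_t$. Thus $n\tau_t$ is $\gamma$-invariant, and (\ref{lin}) holds for the pair $(n\tau_t,\nu\tau_t)$. Both properties pass to convex combinations and weak$^*$ limits. After averaging with an invariant mean on $\R$, we may therefore suppose that $n$ is $\tau$-invariant.

Let $\mathcal S$ be the set of unital, completely positive maps on $M$ that commute with all the maps $x\mapsto x\cdot a$, $\gamma_\omega$, and $\tau_t$. It contains $T_n$ by Lemma \ref{basic}(ii). It is a semigroup, it is compact in the point-weak$^*$ topology, and its right multiplications are continuous. By the Ellis--Numakura lemma, $\mathcal S$ has a minimal closed left ideal containing an idempotent $E$. The closed left ideal $\mathcal ST_nE$ is contained in it and therefore equal to it, so that $E=TT_nE$ for some $T\in\mathcal S$. Consequently, $T_n$ is isometric on $\B:=E(M)$.

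By \cite[Theorem 3.1]{CE}, the product $(x,y)\mapsto E(xy)$ turns $\B$ into a $C^*$-algebra with the given norm, order, and unit. By (\ref{lin}), every positive $y\in\B$ of norm one satisfies $\nu(y)\ge\delta$. An infinite-dimensional unital $C^*$-algebra contains arbitrarily many positive elements of norm one whose sum is at most $1$. Hence $\B$ is finite-dimensional.

Since $E\in\mathcal S$, we have $\Delta(\B)\subset M\ot\B$, $\gamma(\B)\subset\B\ot\hat M$, and $\tau_t(\B)=\B$. Moreover, $\Delta(E(xy))=(\iota\ot E)(\Delta(x)\Delta(y))$ for $x,y\in\B$, and likewise for $\gamma$. So both maps are homomorphisms for the product of $\B$. Choose a basis of $\B$ with $\tau_t(x_j)=q_j^{it}x_j$ and $q_j>0$. By (\ref{S}), Lemma \ref{trace} applies to $\G$ and $\Delta|_\B$. It also applies, with the same $q_j$, to $\hat\G$ and
\[
 \B\to\hat M\ot\B,\qquad x\mapsto\gamma(x)_{21}=W_{21}(1\ot x)W_{21}^*.
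\]
The resulting functional $f$ is thus invariant under both actions, and $f(1)=\sum_jq_j^{-1}>0$.

Let $F=F_+-F_-$ be the Jordan decomposition of the hermitian part of $f\circ E$; then $F_+\ne0$. Let $T$ be one of the unital, positive maps $x\mapsto x\cdot a$ and $\gamma_\omega$, where $a$ and $\omega$ are normal states. Then $F=F_+T-F_-T$ and $\|F_\pm T\|=\|F_\pm\|$, so that $F_+T=F_+$ by uniqueness of the Jordan decomposition. Hence $F_+/F_+(1)$ is a doubly invariant mean.
\end{proof}

The {\it Drinfeld double} of $\G$ is the locally compact quantum group with von Neumann algebra $M\vt\hat M$ and comultiplication
\[
 \Delta_D(X):=(\iota\ot\sigma\ot\iota)\bigl(W_{23}\,(\Delta\ot\hat\Delta)(X)\,W_{23}^*\bigr),
\]
where $\sigma$ is the flip (see \cite{BV}; our conventions are those of \cite{NV}).

\begin{theorem}\label{opthm}
For a locally compact quantum group $\G$, the following are equivalent:
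\begin{enumerate}
\item $L^1(\G)$ is operator amenable.
\item $\G$ is co-amenable, and $L^\infty(\G)$ has a doubly invariant mean.
\item $\G$ is co-amenable, and its Drinfeld double is amenable.
\end{enumerate}
In this case, the operator amenability constant of $L^1(\G)$ is $1$.
\end{theorem}

\begin{proof}
Each of the conditions makes $\G$ co-amenable, so we may fix a left invariant mean $\hat m$ on $\hat M$ by Theorem \ref{coam}.

(i) $\Longrightarrow$ (ii): Let $(d_\alpha)_\alpha$ be an approximate diagonal bounded by $C\ge1$. Write $d_\alpha=\|d_\alpha\|\omega_{\zeta_\alpha,\zeta'_\alpha}$ with unit vectors in $H\ot H$. Passing to a subnet, we may suppose that $d_\alpha$, $\omega_{\zeta'_\alpha}$, and $\omega_{\zeta_\alpha}$ converge weak$^*$ in $(M\vt M)^*$ to $\psi$, $\phi_1$, and $\phi_2$. For any von Neumann algebra $N$, any $X\in M\vt M\vt N$, and $Y:=(\psi\ot\iota)X$, the Cauchy--Schwarz inequality gives
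\begin{equation}\label{CS}
 YY^*\le C^2(\phi_1\ot\iota)(XX^*)\qquad\text{and}\qquad Y^*Y\le C^2(\phi_2\ot\iota)(X^*X).
\end{equation}
Put $\mu:=\phi_1(\,\cdot\ot1)$ and $\nu:=\phi_2(\,\cdot\ot1)$.

For $x\in M$, define
\[
 Z_x:=W_{13}(x\ot1\ot1)W_{23}\qquad\text{and}\qquad\Theta(x):=(\psi\ot\iota)Z_x\in\hat M.
\]
By (\ref{W}),
\[
 (\iota\ot\Delta\ot\iota)Z_x=W_{14}x_1W_{24}W_{34}\qquad\text{and}\qquad(\Delta\ot\iota\ot\iota)Z_x=W_{14}W_{24}\Delta(x)_{12}W_{34}.
\]
Apply $\psi$ to legs $1,2$ of the first expression and to legs $2,3$ of the second. The first result is $(1\ot\Theta(x))W$. By (\ref{virt}), the two results agree, and they equal $W$ if $x=1$. Hence $\Theta(1)=1$, and
\begin{equation}\label{cov}
 W^*(1\ot\Theta(x))W=(\iota\ot\psi\ot\iota)\bigl(W_{24}\Delta(x)_{12}W_{34}\bigr).
\end{equation}
We apply the second inequality of (\ref{CS}) to the definition of $\Theta$, and the first to (\ref{cov}), and obtain
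\begin{equation}\label{two}
 \|\Theta(x)\|^2\le C^2\nu(x^*x),\qquad (a\ot\iota)\bigl(W^*(1\ot\Theta(x)\Theta(x)^*)W\bigr)\le C^2\Psi_\mu((xx^*)\cdot a)
\end{equation}
for all $x\in M$ and all normal states $a$.

Let $\delta:=1/(4C^2)$, and let $0\le y\le1$ satisfy $\nu(y)\le\delta$. Then $\|\Theta(y)\|\le\frac12$, so that $x:=1-y$ satisfies $\Theta(x)\Theta(x)^*\ge\frac14$. Since $xx^*\le x$, it follows from (\ref{two}) that $\Psi_\mu(x\cdot a)\ge\delta$ for all normal states $a$. The state $n:=\hat m\Psi_\mu$ thus satisfies $T_nx\ge\delta$, that is, $\|T_ny\|\le1-\delta$. It is $\gamma$-invariant by Lemma \ref{basic}(i), and Proposition \ref{crit} applies.

(ii) $\Longrightarrow$ (i): Let $m$ be a doubly invariant mean, let $X\in M\vt M$, and put $Y:=WXW^*$. Since the first leg of $\hat V$ lies in $M'$, and that of $V$ in $\hat M'$, we have
\[
 \hat V_{23}Y_{12}\hat V_{23}^*=W_{13}Y_{12}W_{13}^*\qquad\text{and}\qquad V_{23}Y_{12}V_{23}^*=W_{12}\,(\iota\ot\Delta)(X)\,W_{12}^*.
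\]
Apply $m$ to the first legs. By $\gamma$-invariance, the first identity shows that $\Phi_m(X)\ot1$ commutes with $\hat V$, so that $\Phi_m(X)\in M$. The second identity and Lemma \ref{basic}(iii) then give
\[
 \Phi_m\bigl((\iota\ot\iota\ot a)(\iota\ot\Delta)X\bigr)=(\iota\ot a)\Delta(\Phi_mX)\qquad\text{and}\qquad\Phi_m(X\cdot a)=\Phi_m(X)\cdot a
\]
for $a\in L^1(\G)$. Clearly, $\Phi_m\Delta=\iota$. Let $\epsilon\in M^*$ be a weak$^*$ cluster point of an approximate identity as in Theorem \ref{coam}(ii), so that $(\epsilon\ot\iota)\Delta=(\iota\ot\epsilon)\Delta=\iota$. For the state $\psi:=\epsilon\Phi_m$ on $M\vt M$, both sides of the first identity in (\ref{virt}) equal $\Phi_m$, and $\psi\Delta=\epsilon$. Hence $\psi$ is a virtual diagonal of norm one. This also proves the last assertion of the theorem.

(ii) $\Longrightarrow$ (iii): Let $m$ be doubly invariant, and put $\mu:=m\circ(\iota\ot\hat m)$. For $X\in M\vt\hat M$, $x:=(\iota\ot\hat m)X$, and normal states $a$ on $M$ and $\omega$ on $\hat M$, the invariance of $\hat m$ gives
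\[
 \mu\bigl((a\ot\omega\ot\iota\ot\iota)\Delta_DX\bigr)=m(\gamma_\omega(x\cdot a))=m(x)=\mu(X).
\]
So $\mu$ is a left invariant mean for the double.

(iii) $\Longrightarrow$ (ii): Let $\mu$ be a left invariant mean for the double, and put $m:=\mu(\,\cdot\ot1)$. Invariance of $\mu$ at $x\ot1$ means that $\Psi_m(x\cdot a)=m(x)1$ for all normal states $a$. Replacing $x$ by $x\cdot b$ for a normal state $b$, we find that $m(x\cdot b)1=\Psi_m(x\cdot(b*a))=m(x)1$. Thus $m$ is left invariant. Lemma \ref{basic}(iii), with $X=x\ot1$, now yields $W^*(1\ot\Psi_m(x))W=m(x)1$, so that $m$ is $\gamma$-invariant.
\end{proof}

\section{Amenability of $L^1(\G)$}

In view of Proposition \ref{flip}(i), our aim is to show that $R$ is completely bounded if $L^1(\G)$ is amenable. If $C$ exceeds the amenability constant, there is an approximate diagonal consisting of finite sums
\begin{equation}\label{sums}
 d_\alpha=\sum_ka_k\ot b_k\qquad\text{with}\qquad\sum_k\|a_k\|\|b_k\|\le C,
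\end{equation}
where we suppress the dependence of the summands on $\alpha$. We first use it to deal with the scaling group.

\begin{lemma}\label{scal}
If $L^1(\G)$ is amenable, then $\tau$ is trivial.
\end{lemma}

\begin{proof}
By (\ref{S}) for $\hat\G$, we have $\hat S^{-1}(\lambda(a))=(a\ot\iota)(W^*)$. Therefore $t\mapsto\hat\tau_t(\lambda(a))=\lambda(a\tau_{-t})$ extends to a weak$^*$ continuous function on the strip $0\le\operatorname{Im}z\le\frac12$ which is analytic in the interior and bounded by $\|a\|$. For $z,z'$ in this strip and $d_\alpha$ as in (\ref{sums}), let
\[
 F_\alpha(z,z'):=\sum_k\hat\tau_z(\lambda(a_k))\,\hat\tau_{z'}(\lambda(b_k)),
\]
so that $\|F_\alpha(z,z')\|\le C$. For $t\in\R$, define
\[
 g_\alpha(t):=\frac1{\sqrt\pi}\int_\R e^{-r^2}F_\alpha(r+t,r)\,dr=\frac1{\sqrt\pi}\int_\R e^{-(r-t)^2}F_\alpha(r,r-t)\,dr.
\]
The first integral extends $g_\alpha$ to $0\le\operatorname{Im}t\le\frac12$, and the second to $-\frac12\le\operatorname{Im}t\le0$. By Morera's theorem, $g_\alpha$ is analytic on $|\operatorname{Im}t|<\frac12$, where it is bounded by $e^{1/4}C\le2C$. Cauchy's estimate gives
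\[
 \|g_\alpha(t)-g_\alpha(0)\|\le4C|t|\qquad(t\in\R).
\]

Let $y=\lambda(a)$ and $t\in\R$. We have
\[
 \|\hat\tau_t(y)F_\alpha(r+t,r)-F_\alpha(r+t,r)y\|\le\|(a\tau_r)\cdot d_\alpha-d_\alpha\cdot(a\tau_r)\|.
\]
The right hand side is bounded, and it tends to zero uniformly for $r$ in compact sets, because $r\mapsto a\tau_r$ is norm continuous. Hence $\hat\tau_t(y)g_\alpha(t)-g_\alpha(t)y\to0$ in norm. Since $F_\alpha(r,r)=\hat\tau_r(\lambda(\Delta_*d_\alpha))$, the same reasoning shows that $g_\alpha(0)y\to y$ and $\hat\tau_t(y)g_\alpha(0)\to\hat\tau_t(y)$. It follows that $\|\hat\tau_t(y)-y\|\le8C|t|\|y\|$. By Kaplansky's density theorem, this holds for all $y\in\hat M$, so that $\hat\tau$ is uniformly continuous.

Uniform continuity is equivalent to compactness of the Arveson spectrum (\cite[Theorem 8.1.12]{Ped}). Since $\tau_t(w(\omega))=w(\omega\hat\tau_{-t})$, every $f\in L^1(\R)$ with $\int f(t)\hat\tau_{-t}\,dt=0$ satisfies $\int f(t)\tau_t\,dt=0$. Thus $\tau$ is uniformly continuous as well. By the Kadison--Sakai theorem, there are self-adjoint $h\in M$ and $\hat h\in\hat M$ with $\tau_t=\operatorname{Ad}e^{ith}$ and $\hat\tau_t=\operatorname{Ad}e^{it\hat h}$. By (\ref{S}), $W$ commutes with $h\ot1+1\ot\hat h$, that is,
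\[
 \gamma(h)+W(1\ot\hat h)W^*=h\ot1+1\ot\hat h.
\]
Theorem \ref{opthm} provides a doubly invariant mean $m$, and slicing with it gives $\Phi_m(1\ot\hat h)=\hat h$. By Lemma \ref{basic}(iii), with $X=1\ot\hat h$, the operator $1\ot\hat h$ then commutes with $W$. So does $h\ot1$, and hence $h$ is central.
\end{proof}

\begin{proposition}\label{cbR}
If $L^1(\G)$ is amenable with constant $C_0$, then $\|R\|_\cb\le4C_0^2$.
\end{proposition}

\begin{proof}
By Lemma \ref{scal}, we have $S=R$, which has two consequences. First, for $b\in L^1(\G)$, the functional $b^\sharp(x):=\overline{b(R(x)^*)}$ satisfies $\|b^\sharp\|=\|b\|$ and $\lambda(b^\sharp)=\lambda(b)^*$. Second, let $\eta\in H$ be a unit vector, let $(f_j)_j$ be an orthonormal basis of $H$, and put $w_j:=w(\omega_{f_j,\eta})$. Then
\begin{equation}\label{bi}
 \sum_jw_jw_j^*=1\qquad\text{and}\qquad\sum_jw_j^*w_j=1.
\end{equation}
Indeed, $(w_j)_j$ is a row of $W$, and $(R(w_j))_j$ is a row of $W^*$.

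Let $C>C_0$ and $c:=2C$. Splitting each $a_k$ in (\ref{sums}) into four positive parts and rescaling, we may suppose that
\[
 a_k\ge0,\qquad\|b_k\|\le1,\qquad\text{and}\qquad\rho(1)\le c,\quad\text{where }\rho:=\sum_ka_k.
\]
Consider the semi-inner product $(x|y):=\frac12\rho(y^*x+xy^*)$ on $M$. By Sakai's linear Radon--Nikod\'ym theorem (\cite[Proposition 1.24.4]{Sak}), there are positive $h_k\in M$ with $a_k=(\,\cdot\,|h_k)$. We may compress them by the support $s$ of $\rho$. Then $s-\sum_kh_k$ is a null vector lying in $sMs$, so that $\sum_kh_k=s\le1$. Define
\[
 P_\alpha(a):=\sum_la(h_l)b_l^\sharp\quad(a\in L^1(\G))\qquad\text{and}\qquad v_\alpha:=\Delta_*(P_\alpha\ot\iota)d_\alpha=\sum_{k,l}a_k(h_l)\,b_l^\sharp*b_k.
\]
Then $\|P_\alpha\|\le1$ and $\|v_\alpha\|\le c$.

We first bound $\lambda(v_\alpha)$ from below. Let $\zeta\in H$, put $\zeta_k:=\lambda(b_k)\zeta$ and $z_j:=\sum_k\la f_j,\zeta_k\ra h_k$, and let $\eta$ and $w_j$ be as above. Then
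\[
 \la\lambda(\Delta_*d_\alpha)\zeta,\eta\ra=\sum_{j,k}\la\zeta_k,f_j\ra a_k(w_j)=\sum_j(w_j|z_j).
\]
By (\ref{bi}), we have $\sum_j(w_j|w_j)=\rho(1)\le c$, whereas
\[
 \sum_j(z_j|z_j)=\sum_{k,l}a_k(h_l)\la\zeta_k,\zeta_l\ra=\la\lambda(v_\alpha)\zeta,\zeta\ra.
\]
Since $\eta$ is arbitrary, the Cauchy--Schwarz inequality yields $\|\lambda(\Delta_*d_\alpha)\zeta\|^2\le c\la\lambda(v_\alpha)\zeta,\zeta\ra$. Now $\lambda(\Delta_*d_\alpha)\to1$ strongly. After passing to a subnet, $\lambda(v_\alpha)$ therefore converges weak$^*$ to some $g\in\hat M$ with
\begin{equation}\label{low}
 g\ge c^{-1}1.
\end{equation}

Next, we use the commutation property of the diagonal. Let $K_\alpha(a):=\Delta_*(P_\alpha\ot\iota)(a\cdot d_\alpha)$. Then
\begin{equation}\label{near}
 \|K_\alpha(a)-v_\alpha*a\|\le\|a\cdot d_\alpha-d_\alpha\cdot a\|\to0\qquad(a\in L^1(\G)),
\end{equation}
and the adjoint of $K_\alpha$ satisfies
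\[
 RK_\alpha^*(x)=\sum_{k,l}(b_l^\sharp*b_k)(x)\;R\bigl((\iota\ot a_k)\Delta(h_l)\bigr)\qquad(x\in M).
\]
The functionals in this sum have norm at most one, and the operators are positive with sum at most $c$. So $RK_\alpha^*$ is a contraction into a finite-dimensional, commutative $C^*$-algebra, followed by a positive map of norm at most $c$. Hence $\|RK_\alpha^*\|_\cb\le c$. Let $L\colon M\to M$ be a point-weak$^*$ cluster point of $(K_\alpha^*)_\alpha$. By (\ref{near}),
\begin{equation}\label{L}
 \|RL\|_\cb\le c\qquad\text{and}\qquad L(w(\omega))=(\iota\ot\omega)((1\ot g)W)\quad(\omega\in\hat M_*).
\end{equation}

It remains to replace $g$ by a scalar. Let $\eta$ and $w_j$ be as above, and let $x=w(\omega)$. By (\ref{W}), we have $xw_j=w((\omega_{f_j,\eta}\ot\omega)\hat\Delta)$, so that (\ref{L}) gives
\[
 L(xw_j)=(\iota\ot\omega_{f_j,\eta}\ot\omega)\bigl(\hat\Delta(g)_{23}W_{13}W_{12}\bigr).
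\]
Consequently, with weak$^*$ convergence and with $g_\eta:=(\omega_\eta\ot\iota)\hat\Delta(g)$,
\[
 L_\eta(x):=\sum_jL(xw_j)w_j^*=(\iota\ot\omega_\eta\ot\omega)\bigl(\hat\Delta(g)_{23}W_{13}W_{12}W_{12}^*\bigr)=(\iota\ot\omega)((1\ot g_\eta)W).
\]
On the other hand, $RL_\eta(x)=\sum_jR(w_j)^*\,RL(xw_j)$. By (\ref{bi}), the row $(R(w_j)^*)_j$ and the column $(w_j)_j$ both have norm one. Therefore $\|RL_\eta\|_\cb\le c$ on $w(\hat M_*)$.

By Theorem \ref{coam}, there is a right invariant mean $\hat m$ on $\hat M$. It is a weak$^*$ limit of vector states $\omega_\eta$, and along these, $g_\eta\to\hat m(g)1$ and $L_\eta(x)\to\hat m(g)x$ in the weak$^*$ topology. As $\hat m(g)\ge c^{-1}$ by (\ref{low}), the restriction of $R$ to $w(\hat M_*)$ has cb-norm at most $c^2$. Since $R$ is normal, Kaplansky's density theorem gives $\|R\|_\cb\le c^2=4C^2$.
\end{proof}

\begin{theorem}\label{amthm}
For a locally compact quantum group $\G$, the following are equivalent:
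\begin{enumerate}
\item $L^1(\G)$ is amenable.
\item $\G$ is amenable and co-amenable, and $L^\infty(\G)$ is subhomogeneous.
\end{enumerate}
In this case, the scaling group is trivial, and the amenability constant of $L^1(\G)$ lies between $\frac12\sqrt N$ and $N$, where $N$ is the degree of $L^\infty(\G)$.
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii): By Theorem \ref{opthm}, $\G$ is amenable and co-amenable. Propositions \ref{cbR} and \ref{flip}(i) give subhomogeneity along with the lower bound, and $\tau$ is trivial by Lemma \ref{scal}.

(ii) $\Longrightarrow$ (i): Let $m$ and $\hat m$ be left invariant means on $M$ and $\hat M$. Let $Z$ be the center-valued trace of $M$, and put $\nu:=mZ$. For $y\ge0$, we have $y\le NZ(y)$ and thus $\gamma(y)\le NZ(y)\ot1$, so that $\Psi_m(y)\le N\nu(y)1$. By Lemma \ref{basic}(iii), we also have $\Psi_m(y\cdot a)\le N\nu(y)1$ for every normal state $a$. The $\gamma$-invariant state $n:=\hat m\Psi_m$ therefore satisfies $\|T_ny\|\le N\nu(y)$, and Proposition \ref{crit} applies with $\delta=1/(2N)$. By Theorem \ref{opthm}, $L^1(\G)$ is operator amenable with constant $1$. By Proposition \ref{flip}(ii), it is amenable with constant at most $N$.
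\end{proof}

\begin{remark}
For commutative $L^\infty(\G)$, Theorem \ref{amthm} is Johnson's theorem. For the dual of a group $G$, it is the theorem of Forrest and Runde, because the group von Neumann algebra is subhomogeneous exactly when $G$ is virtually abelian (see \cite{FR}).
\end{remark}

\section{(Non-)operator amenability for bicrossed products}

Let $G$ be a second countable, locally compact group with closed subgroups $A$ and $B$ such that $G=AB$ and $A\cap B=\{e\}$. There are continuous maps $p,r\colon G\to A$ and $q\colon G\to B$ determined by
\[
 x\in p(x)B,\qquad x\in Br(x),\qquad x\in q(x)A.
\]
For a homeomorphism $\theta$ of $G\times G$ that preserves the Haar measure class, let $U_\theta$ be the unitary on $L^2(G\times G)$ that sends $\zeta$ to $\zeta\circ\theta$ times the square root of the Radon--Nikod\'ym derivative. Then $U_{\theta\circ\theta'}=U_{\theta'}U_\theta$. Let $\lambda_G$ be the left regular representation, and put
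\[
 \theta_A(x,y):=(x,p(x)y),\qquad\theta_B(x,y):=(q(y)^{-1}x,y).
\]
The {\it bicrossed product} of $A$ and $B$ (\cite{BS}, \cite{VV}) is the locally compact quantum group $\G$ on $H=L^2(G)$ with
\[
 M=\bigl(L^\infty(G/B)\cup\lambda_G(B)\bigr)'',\qquad\hat M=\bigl(L^\infty(G/A)\cup\lambda_G(A)\bigr)'',\qquad W^*=U_{\theta_A}U_{\theta_B}.
\]
We identify $G/B$ with $A$ and $G/A$ with $B$. Then $\Delta$ and $\hat\Delta$ restrict to the comultiplications of the groups $A$ and $B$ on $L^\infty(G/B)$ and $L^\infty(G/A)$. For $b\in B$, we have $\Delta(\lambda_G(b))=(\lambda_G(b)\ot1)u_b$, where $u_b\in L^\infty(A)\vt M$ is the function $a\mapsto\lambda_G(p(ba)^{-1}ba)$. The algebra $M$ is the crossed product $L^\infty(A)\rtimes B$, and the weight dual to the right Haar integral of $A$ is a right Haar weight. (The comultiplication in \cite{VV} is the opposite of ours, so that this weight is left invariant there.)

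We need an averaging argument in the manner of V.\ Losert and H.\ Rindler (\cite{LR}):

\begin{lemma}\label{avg}
Let $\Gamma$ be an amenable, second countable, locally compact group. Suppose that $\Gamma$ acts continuously on $G$, preserving the Haar measure class, and on a metrizable space $Y$, fixing $y_0\in Y$. Let $\pi$ be the associated unitary representation on $L^2(G)$, and let $\kappa\colon G\to Y$ be continuous and equivariant with $\kappa(e)=y_0$. Then there is a sequence of unit vectors $\xi_n\in L^2(G)$ such that:
\begin{enumerate}
\item $\|\pi(g)\xi_n-\xi_n\|\to0$ for each $g\in\Gamma$;
\item for each neighborhood $O$ of $y_0$, the vector $\xi_n$ eventually vanishes off $\kappa^{-1}(O)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(\mu_n)_n$ be a Reiter sequence of compactly supported probability measures on $\Gamma$, and let $(O_n)_n$ be a decreasing neighborhood base at $y_0$. By compactness, there is a neighborhood $G_n$ of $e$ with $\kappa(gx)\in O_n$ for $g\in\operatorname{supp}\mu_n$ and $x\in G_n$. Let $\nu_n$ be an absolutely continuous probability measure carried by $G_n$, and let $\xi_n$ be the square root of the density of $\int g\nu_n\,d\mu_n(g)$. Then (ii) holds, and $\|\pi(g)\xi_n-\xi_n\|^2\le\|g\mu_n-\mu_n\|$.
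\end{proof}

The following facts are known (\cite{DQV}, \cite{VV}); we derive them in our conventions.

\begin{proposition}\label{known}
Let $\G$ be the bicrossed product of $A$ and $B$. Then:
\begin{enumerate}
\item $\G$ is co-amenable if and only if $B$ is amenable. If $A$ is amenable, then $\hat\G$ is co-amenable.
\item If $G$ is discrete, then $\G$ is a Kac algebra.
\item If $\tau$ is trivial, then each $b\in B$ multiplies the right Haar measure of $A=G/B$ by a constant.
\end{enumerate}
\end{proposition}

\begin{proof}
If $B$ is amenable, apply Lemma \ref{avg} to its action by left translation and the quotient map onto $G/B$. The vectors $\xi_n\ot\eta$ are then asymptotically fixed by $U_{\theta_A}$ and $U_{\theta_B}$, so that $\G$ is co-amenable. The argument for $A$ and $\hat\G$ is the same. If $\G$ is co-amenable, then $\hat M$ has a left invariant mean, which restricts to one on $L^\infty(B)$. This proves (i).

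The modular group $\sigma'$ of the right Haar weight fixes $L^\infty(A)$. Moreover, $\sigma'_t(\lambda_G(b))=\lambda_G(b)k_b^{it}$, where $k_b$ is the Radon--Nikod\'ym derivative of $b$ on $A$ times the modular function of $B$ at $b$ (\cite[Theorem X.1.17]{Tak}). We also have $\Delta\sigma'_t=(\sigma'_t\ot\tau_{-t})\Delta$ (\cite{KV1}). If $G$ is discrete, then $\sigma'$ is trivial, and hence so is $\tau$. Both Haar weights are then traces, which gives (ii). If $\tau$ is trivial, evaluating the same identity at $\lambda_G(b)$ yields $\Delta(k_b^{it})=k_b^{it}\ot1$ for all $t$, so that $k_b$ is constant.
\end{proof}

\begin{theorem}\label{bithm}
For the bicrossed product $\G$ associated with $G=AB$, the following are equivalent:
\begin{enumerate}
\item $L^1(\G)$ is operator amenable.
\item $G$ is amenable.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Longrightarrow$ (ii): By Proposition \ref{known}(i), $B$ is amenable. For $F\in L^\infty(G/B)$, the operators $\Delta(F)$ and $\gamma(F)$ are the multiplications by $(x,y)\mapsto F(p(x)y)$ and $(x,y)\mapsto F(q(y)x)$. A doubly invariant mean, which exists by Theorem \ref{opthm}, thus restricts to a mean on $L^\infty(G/B)$ that is topologically invariant, and hence invariant, under both $A$ and $B$. This mean is invariant under $G$. Since $B$ is amenable, so is $G$ (\cite{Eym}).

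(ii) $\Longrightarrow$ (i): By Proposition \ref{known}(i), $\G$ is co-amenable, so it suffices to find a doubly invariant mean. Define
\[
 \kappa(x):=xp(x)^{-1}\qquad\text{and}\qquad g\star x:=g\kappa(x)g^{-1}p(gx)\qquad(g,x\in G).
\]
Then $p(g\star x)=p(gx)$ and $\kappa(g\star x)=g\kappa(x)g^{-1}$, so that $\star$ is a continuous action of $G$ on itself. For $a\in A$ and $b\in B$, we have $g\star(ab)=p(ga)\,b_1bb_1^{-1}$ with $b_1=p(ga)^{-1}ga\in B$. Hence $\star$ preserves the Haar measure class. Note also that $a\star x=ax$ for $a\in A$.

Apply Lemma \ref{avg} to $\star$, to the conjugation action on $Y=G$, and to $\kappa$. Let $m\in M^*$ be a weak$^*$ cluster point of the resulting states $\omega_{\xi_n}$, and let $\eta\in H$. Since $q(y)=q(\kappa(y))$, the vectors $\eta\ot\xi_n$ are asymptotically fixed by $U_{\theta_B}$. By dominated convergence, they are also asymptotically fixed by $U_{\theta_A}$, and thus by $W$. It follows that $m$ is left invariant.

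To see that $m$ is $\gamma$-invariant, consider
\begin{align*}
 \theta_1(x,y)&:=(q(y)\star x,\,y), & \theta_2(x,y)&:=(x,\,r(\kappa(x))y),\\
 \theta_3(x,y)&:=(xq(y)^{-1},\,y), & \theta_4(x,y)&:=(x,\,r(x)y).
\end{align*}
We claim that $\theta_2\theta_1\theta_B\theta_A=\theta_4\theta_3$. Put $a:=p(x)$ and $b:=q(ay)$, so that $\theta_B\theta_A(x,y)=(b^{-1}x,ay)$. Then $b\star(b^{-1}x)=xb_0$ with $b_0:=p(b^{-1}a)^{-1}b^{-1}a\in B$. From $ay\in bA$, we get $Ab_0=Ab^{-1}a=Ay^{-1}$, and thus $b_0=q(y)^{-1}$. With $x':=xq(y)^{-1}$, we have $p(x')=a$ and therefore $r(\kappa(x'))ay=r(x')y$. This proves the claim, which means that
\[
 W^*U_{\theta_1}U_{\theta_2}=U_{\theta_3}U_{\theta_4}=:U.
\]
Right translations by $B$ and multiplications by functions on $B\backslash G$ commute with $M$, so that $U$ commutes with $M\ot1$. By the two parts of Lemma \ref{avg}, the vectors $\xi_n\ot\eta$ are asymptotically fixed by $U_{\theta_1}$ and $U_{\theta_2}$. Hence $\|(W^*-U)(\xi_n\ot\eta)\|\to0$, and
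\[
 \la\gamma(z)(\xi_n\ot\eta),\xi_n\ot\eta\ra-\la z\xi_n,\xi_n\ra\|\eta\|^2\to0\qquad(z\in M).
\]
So $m$ is $\gamma$-invariant, and Theorem \ref{opthm} applies.
\end{proof}

A product of two amenable subgroups need not be amenable, and this disproves the conjecture for Kac algebras:

\begin{corollary}\label{kac}
There is a Kac algebra $\G$ such that $\G$ and $\hat\G$ are both amenable and co-amenable, but $L^1(\G)$ is not operator amenable.
\end{corollary}

\begin{proof}
Let $G$ be the discrete group $\mathrm{GL}_2(\mathbb Q)$, acting on the rational vector space $\mathbb Q(i)$. Let $A:=\mathbb Q(i)^\times$, acting by multiplication, and let $B\cong\mathbb Q\rtimes\mathbb Q^\times$ be the stabilizer of $1$. Since $A$ is simply transitive on the non-zero vectors, we have $G=AB$ and $A\cap B=\{e\}$. Both subgroups are solvable, whereas $G$ contains a non-abelian free group. Now apply Proposition \ref{known} and Theorems \ref{coam} and \ref{bithm}.
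\end{proof}

Finally, the obstruction found in \cite{CLR} and \cite{Cra} does not extend to general quantum groups:

\begin{corollary}\label{nonkac}
There is a locally compact quantum group $\G$ with non-trivial scaling group such that $L^1(\G)$ is operator amenable.
\end{corollary}

\begin{proof}
Regard $A:=\R\times\mathbb Z/2\mathbb Z$ as a pair of lines. Let $G$ be the group of those bijections of $A$ that send each line onto a line by an increasing affine map. This is the wreath product of the $ax+b$ group with $\mathbb Z/2\mathbb Z$, and so it is a solvable Lie group. It contains $A$ as the group of translations, and, if $B$ is the stabilizer of $0$, then $G=AB$ and $A\cap B=\{e\}$. By Theorem \ref{bithm}, the bicrossed product has an operator amenable convolution algebra. The element of $B$ that dilates the line through $0$ by the factor $2$ and fixes the other line pointwise does not multiply Haar measure by a constant. Hence $\tau$ is non-trivial by Proposition \ref{known}(iii).
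\end{proof}

\begin{thebibliography}{Rua2}
\small
\bibitem[BS]{BS} S.\ Baaj and G.\ Skandalis, Unitaires multiplicatifs et dualit\'e pour les produits crois\'es de $C^*$-alg\`ebres. {\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.} (4) {\bf 26} (1993), 425--488.
\bibitem[BT]{BT} E.\ B\'edos and L.\ Tuset, Amenability and co-amenability for locally compact quantum groups. {\it Internat.\ J.\ Math.} {\bf 14} (2003), 865--884.
\bibitem[BV]{BV} S.\ Baaj and S.\ Vaes, Double crossed products of locally compact quantum groups. {\it J.\ Inst.\ Math.\ Jussieu} {\bf 4} (2005), 135--173.
\bibitem[CE]{CE} M.-D.\ Choi and E.\ G.\ Effros, Injectivity and operator spaces. {\it J.\ Funct.\ Anal.} {\bf 24} (1977), 156--209.
\bibitem[CLR]{CLR} M.\ Caspers, H.\ H.\ Lee, and \'E.\ Ricard, Operator biflatness of the $L^1$-algebras of compact quantum groups. {\it J.\ Reine Angew.\ Math.} {\bf 700} (2015), 235--244.
\bibitem[Cra]{Cra} J.\ Crann, Inner amenability and approximation properties of locally compact quantum groups. {\it Indiana Univ.\ Math.\ J.} {\bf 68} (2019), 1721--1766.
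\bibitem[DQV]{DQV} P.\ Desmedt, J.\ Quaegebeur, and S.\ Vaes, Amenability and the bicrossed product construction. {\it Illinois J.\ Math.} {\bf 46} (2002), 1259--1277.
\bibitem[Dual]{Dual} Amenability and co-amenability in non-abelian group duality. Preprint (2006), arXiv:math/0604053.
\bibitem[ER]{ER} E.\ G.\ Effros and Z.-J.\ Ruan, {\it Operator Spaces}. Oxford University Press, 2000.
\bibitem[Eym]{Eym} P.\ Eymard, {\it Moyennes invariantes et repr\'esentations unitaires}. Lecture Notes in Math.\ 300, Springer, 1972.
\bibitem[FR]{FR} B.\ E.\ Forrest and V.\ Runde, Amenability and weak amenability of the Fourier algebra. {\it Math.\ Z.} {\bf 250} (2005), 731--744.
\bibitem[Ham]{Ham} M.\ Hamana, Injective envelopes of $C^*$-dynamical systems. {\it T\^ohoku Math.\ J.} {\bf 37} (1985), 463--487.
\bibitem[HHN]{HHN} E.\ Habbestad, L.\ Hataishi, and S.\ Neshveyev, Noncommutative Poisson boundaries and Furstenberg--Hamana boundaries of Drinfeld doubles. {\it J.\ Math.\ Pures Appl.} {\bf 159} (2022), 313--347.
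\bibitem[HNR]{HNR} Z.\ Hu, M.\ Neufang, and Z.-J.\ Ruan, Multipliers on a new class of Banach algebras, locally compact quantum groups, and topological centres. {\it Proc.\ London Math.\ Soc.} {\bf 100} (2010), 429--458.
\bibitem[Joh1]{Joh1} B.\ E.\ Johnson, Cohomology in Banach algebras. {\it Mem.\ Amer.\ Math.\ Soc.} {\bf 127} (1972).
\bibitem[Joh2]{Joh2} B.\ E.\ Johnson, Approximate diagonals and cohomology of certain annihilator Banach algebras. {\it Amer.\ J.\ Math.} {\bf 94} (1972), 685--698.
\bibitem[KN]{KN} M.\ Kalantar and M.\ Neufang, From quantum groups to groups. {\it Canad.\ J.\ Math.} {\bf 65} (2013), 1073--1094.
\bibitem[KV1]{KV1} J.\ Kustermans and S.\ Vaes, Locally compact quantum groups. {\it Ann.\ Sci.\ \'Ecole Norm.\ Sup.} (4) {\bf 33} (2000), 837--934.
\bibitem[KV2]{KV2} J.\ Kustermans and S.\ Vaes, Locally compact quantum groups in the von Neumann algebraic setting. {\it Math.\ Scand.} {\bf 92} (2003), 68--92.
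\bibitem[LR]{LR} V.\ Losert and H.\ Rindler, Asymptotically central functions and invariant extensions of Dirac measure. In: {\it Probability Measures on Groups VII}, Lecture Notes in Math.\ 1064, Springer, 1984, 368--378.
\bibitem[NV]{NV} R.\ Nest and C.\ Voigt, Equivariant Poincar\'e duality for quantum group actions. {\it J.\ Funct.\ Anal.} {\bf 258} (2010), 1466--1503.
\bibitem[Ped]{Ped} G.\ K.\ Pedersen, {\it $C^*$-Algebras and Their Automorphism Groups}. Academic Press, 1979.
\bibitem[Rua1]{Rua1} Z.-J.\ Ruan, The operator amenability of $A(G)$. {\it Amer.\ J.\ Math.} {\bf 117} (1995), 1449--1474.
\bibitem[Rua2]{Rua2} Z.-J.\ Ruan, Amenability of Hopf von Neumann algebras and Kac algebras. {\it J.\ Funct.\ Anal.} {\bf 139} (1996), 466--499.
\bibitem[Sak]{Sak} S.\ Sakai, {\it $C^*$-Algebras and $W^*$-Algebras}. Springer, 1971.
\bibitem[Tak]{Tak} M.\ Takesaki, {\it Theory of Operator Algebras II}. Springer, 2003.
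\bibitem[VV]{VV} S.\ Vaes and L.\ Vainerman, Extensions of locally compact quantum groups and the bicrossed product construction. {\it Adv.\ Math.} {\bf 175} (2003), 1--101.
\end{thebibliography}
\end{document}
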